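\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\G{\mathbb{G}}\def\P{\mathbb{P}}
\def\O{\mathcal{O}}\def\cG{\mathcal{G}}\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}\def\cH{\mathcal{H}}\def\bC{\mathbf{C}}
\def\m{\mathfrak{m}}\def\n{\mathfrak{n}}
\DeclareMathOperator{\Ar}{Ar}\DeclareMathOperator{\bAr}{bAr}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}

\begin{document}

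\title[A slope decomposition of the Artin conductor]{A slope decomposition of the Artin conductor and the base change conductor beyond ordinary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chai and Kappen expressed the base change conductor of a twisted formal torus through a bisection of the Artin character. Over $k((t))$, with $k$ algebraically closed of characteristic $p$, we replace the torus by an arbitrary $p$-divisible formal group over $k$. The conductor then varies within an isogeny class. We prove a formula for its minimum in terms of a canonical finite decomposition of the Artin character, indexed by rational slopes, whose first moment is the bisection. This applies to all potentially constant abelian varieties. The same decomposition bounds from below the Newton polygons of Galois covers of curves, for any finite group and any prescribed wild ramification. We show that the bound is attained exactly once the branch points are repeated suitably often and the genus of the base is large.
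\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The base change conductor $c(A)$ of a semiabelian variety $A$ over a local field $K$ compares the Lie algebra of its N\'eron model with the one obtained after semistable reduction. For a torus it is half of an Artin conductor, by the theorem of Chai, Yu and de Shalit \cite{CY}. Chai and Kappen \cite{CK} constructed a bisection $\Ar_K=\bAr_K+\overline{\bAr_K}$ of the Artin distribution, and they proved that
\[
c(T)\,=\,\bAr_K(X^*(T))\qquad\qquad(*)
\]
for every Galois twist $T$ of a formal torus. This computes $c(A)$ for potentially ordinary $A$. Outside the ordinary case, $c$ is not an isogeny invariant (\cite{Ch} 6.10). There are results for tame ramification \cite{HN}, for Jacobians in terms of regular models \cite{EHN}, and on exact sequences, duality and isogenies \cite{OS,GRS}. We know of no analog of $(*)$ for wild ramification and other Newton polygons.

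We give such an analog in equal characteristic. Let $k$ be algebraically closed of characteristic $p>0$, let $K=k((t))$, and let $L/K$ be a finite Galois extension with group $\Gamma$. By a \emph{$\Gamma$-group} we mean a $p$-divisible formal group $G$ over $k$ with an action of $\Gamma$. Its twist by $L/K$ has a base change conductor $c(G)$, cf.\ Section \ref{neronsec}. Formal tori give the objects in $(*)$, and an abelian $K$-variety which becomes constant over $L$ gives a $\Gamma$-group with the same conductor. Let $c^{\min}(G)$ be the minimum of $c$ on the $\Gamma$-equivariant isogeny class of $G$. Let $\chi_{G,\mu}$ be the character of $\Gamma$ on the slope $\mu$ part of the contravariant Dieudonn\'e isocrystal of $G$. For a torus, only $\mu=1$ occurs, with the character of $X^*$.

\begin{thm}\label{introthm1}
There is a unique finite decomposition
\[
\Ar_{L/K}\,=\,\sum_{\lambda\in\Q\cap[0,1]}\Ar^\lambda_{L/K}
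\]
into nonnegative rational combinations of characters of $\Q_p[\Gamma]$-modules such that, for every $\Gamma$-group $G$,
\[
c^{\min}(G)\,=\,\sum_{\lambda<\mu}(\mu-\lambda)\,(\Ar^\lambda_{L/K}|\chi_{G,\mu})\;.
\]
The conjugate of $\Ar_{L/K}^\lambda$ is $\Ar_{L/K}^{1-\lambda}$, and $\sum_\lambda(1-\lambda)\Ar^\lambda_{L/K}$ is the $\Q_p$-rational bisection $\bAr^{(p)}_{L/K}$ of \cite{CK}.
\end{thm}

The characters $\Ar^\lambda$ are identified by our second theorem, which concerns curves. Let now $\Gamma$ be any finite group. A \emph{ramification datum} $\cR$ is a finite family of subgroups $\Gamma_j\subseteq\Gamma$, each with a faithful $k$-linear action on $k[[u]]$. A $\Gamma$-cover $Y\to C$ of smooth projective curves has \emph{type} $n\cR$ if its branch locus consists of $n$ points for each $j$, with the given local action. Adding up the local conductors, we obtain in the same way a decomposition $\sum_\lambda\Ar^\lambda_\cR$ of the sum of the induced Artin characters, cf.\ Theorem \ref{mainthm}. Let $h_Y^\lambda$ be the character of the slope $\lambda$ part of $H^1_{\rm cris}(Y)_\Q$. Put $\varepsilon_\lambda=1$ for $\lambda\in\{0,1\}$ and $\varepsilon_\lambda=0$ otherwise, and
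\[
h^\lambda_{n,g}\,:=\,n\Ar^\lambda_\cR\,+\,\varepsilon_\lambda\big((g-1)\mathbf r_\Gamma+\mathbf 1_\Gamma\big)\;,
\]
where $\mathbf r_\Gamma$ is the regular and $\mathbf 1_\Gamma$ the trivial character.

\begin{thm}\label{introthm2}
Let $\Gamma$ and $\cR$ be arbitrary.
\begin{enumerate}
\item Let $Y$ be a connected cover of type $n\cR$ of a curve of genus $g$. For every character $\chi$ of a $\Q_p[\Gamma]$-module and all $\mu\in[0,1]$,
\[
\sum_{\lambda<\mu}(\mu-\lambda)(h_Y^\lambda|\chi)\,\leq\,\sum_{\lambda<\mu}(\mu-\lambda)(h_{n,g}^\lambda|\chi)\;,
\]
with equality for $\mu=1$.
\item There are $n_0\geq1$ and $g_0$ such that for all $a\geq1$, $n=an_0$ and $g\geq ag_0$, some such cover over $k$ satisfies $h_Y^\lambda=h_{n,g}^\lambda$ for all $\lambda$.
\end{enumerate}
\end{thm}

For $g\geq1$, part (i) says that the Newton polygon of the $\chi$-part of $H^1_{\rm cris}(Y)$ lies on or above the polygon with multiplicities $(h^\lambda_{n,g}|\chi)$, with the same endpoints. In the range of (ii), the lowest Newton polygon of a cover is therefore computed by base change conductors. For abelian $\Gamma$, Kramer-Miller proved lower bounds by irregular Hodge polygons \cite{KM1,KM2}. These are attained only under congruence conditions on $p$; see \cite{BP,KMU}. Generic polygons of abelian covers of the line are studied in \cite{BF} for large $p$ and in \cite{Bl} in the tame case. Theorem \ref{introthm2} puts no condition on $p$, on the group or on the ramification. As an application, we determine which ramification data have a multiple that is realized by an ordinary curve (Corollary \ref{ordcor}).

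Let us state the limits of these results. We do not treat mixed characteristic, or abelian varieties whose formal group is not potentially constant. For the latter, the formula is not even a lower bound (Remark \ref{nonconstrem}). The proof does not give useful values of $n_0$ and $g_0$, and we compute the $\Ar^\lambda$ in closed form only in special cases.

The proof goes as follows. To a cover $Y\to C$ and a $\Gamma$-group $G$ we attach a formal group $\Phi_Y(G)$ in the manner of Artin and Mazur \cite{AM}: the first cohomology of the formal N\'eron model over $C$. Its dimension is governed by $c(G)$, and that of its $p$-divisible quotient by the slopes of $Y$. This gives an inequality, which is a formal counterpart of the formula for the dimension of the Tate--Shafarevich group due to Milne, Ulmer and Lai--Longhi--Suzuki--Tan--Trihan; see \cite{LLSTT}. The main point is a converse: if $G$ has minimal conductor in its isogeny class, then $\Phi_Y(G)$ is $p$-divisible for some $Y$. We construct $Y$ by sewing independent copies of a given cover along many handles. The principle that a stability condition forces vanishing for a general test object is borrowed from Faltings \cite{Fa} and Crawley-Boevey \cite{CB}. Formal patching was applied to Newton polygons in \cite{BP}. Finally, an integrality argument for convex functions, modelled on Kedlaya's criterion (\cite{Ke} \S2.4), shows that a single cover works for all isogeny classes.

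Section \ref{notsec} fixes notation. In Section \ref{phisec}, we define N\'eron models and $\Phi_Y(G)$, and we prove the inequality. Section \ref{kersec} studies the kernel and the cokernel of the map on $\Phi_Y$ induced by an isogeny. Section \ref{sewsec} contains the sewing argument. The two theorems are proved in Section \ref{formulasec}, and Section \ref{applsec} gives applications.

\section{Notation}\label{notsec}

The letter $\Omega$ denotes an algebraically closed extension of $k$, and $x_+=\max(x,0)$. For class functions on $\Gamma$, we put $\overline\chi(\gamma)=\chi(\gamma^{-1})$, and $(\cdot|\cdot)$ is the usual pairing. A class function is \emph{effective} if it is a nonnegative rational combination of characters of $\Q_p[\Gamma]$-modules. The character of an action of $\Gamma$ on an isocrystal takes values in $\Q_p$, hence is effective.

Formal groups are commutative, smooth and of finite dimension. We regard them as functors on nilpotent algebras, extended to complete algebras by passing to the limit. We write $M(G)$ for the Cartier module of $p$-typical curves, so that $\Lie G=M(G)/VM(G)$. By Cartier's theorem \cite{Zi}, formal groups over a ring of characteristic $p$ are equivalent to Cartier modules $M$ which are $V$-torsion free, $V$-adically complete and separated, with $M/VM$ finite projective.

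Over $\Omega$, the image, the cokernel and the reduced kernel of a homomorphism of formal groups are formal groups. A formal group killed by $p$ is a power of $\hat\G_a$. Every formal group $\Phi$ is an extension of a $p$-divisible one by one which is killed by a power of $p$. Hence
\begin{equation}\label{dimineq}
\dim\Phi\ \geq\ \text{the sum of the slopes of $V$ on }M(\Phi)_\Q\;,
\end{equation}
with equality if and only if $\Phi[p]$ is finite. For a $\Gamma$-group $G$, the part of $M(G)_\Q$ on which $V$ has slope $\mu$ has character $\overline{\chi_{G,\mu}}$. Isogenies of $\Gamma$-groups are always equivariant.

\begin{lem}\label{limitlem}
Let $A$ be a noetherian ring, let $x=(x_1,\dots,x_e)$, and let $I\subseteq(x)$ be an ideal of $A[[x]]$. For a field $E$ over $A$, put $\delta(E)=\dim E[[x]]/I$.
\begin{enumerate}
\item The function $\delta$ on $\Spec A$ does not decrease under specialization, and $\{\delta>0\}$ is closed.
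\item Let $A=\Omega[[q]]$, and let $R$ be the quotient of $A[[x]]/I$ by its $q$-power torsion. Then $\dim R/qR\geq\delta(\Omega((q)))$.
\end{enumerate}
\end{lem}
\begin{proof}
For each $r$, the length of $E[[x]]/(I+(x)^r)$ is upper semicontinuous, and $\delta>0$ holds if and only if this length is $\geq r$ for all $r$. This gives (i). In (ii), the completed local ring of $R$ at the nonmaximal prime $(x)$ is $\Omega((q))[[x]]/I$, so $\dim R\geq\delta(\Omega((q)))+1$.
\end{proof}

\section{Formal N\'eron models and their cohomology}\label{phisec}

We fix a finite group $\Gamma$ and a ramification datum $\cR$. In this section, we bound the base change conductor from below by the slopes of any cover of type $n\cR$.

\subsection{The base change conductor of a $\Gamma$-group}\label{neronsec}
Let $B$ be $\Omega[[t]]$ or the coordinate ring of a smooth affine curve over $\Omega$. Let $B'$ be its normalization in a $\Gamma$-Galois algebra, and let $G$ be a $\Gamma$-group. We let $\Gamma$ act diagonally on $M(G_{B'})$, and we put $M=M(G_{B'})^\Gamma$. Since $V$ is injective, $M/VM$ is a $B$-submodule of $(\Lie G\otimes B')^\Gamma$. It contains all traces, so it is projective of rank $\dim G$.

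\begin{defi}
The \emph{N\'eron model} of $G$ is the formal group $\cG$ over $B$ with Cartier module $M$. For $B=\O_K$ and $B'=\O_L$, we put
\[
c(G)\,:=\,\frac1{[L:K]}\length_{\O_L}\coker\big(\Lie\cG\otimes_{\O_K}\O_L\to\Lie G\otimes_k\O_L\big)\;.
\]
\end{defi}

There is a canonical map $\cG_{B'}\to G_{B'}$, which is an isomorphism where $B'/B$ is \'etale. Every curve decomposes functorially into $p$-typical ones, so
\begin{equation}\label{neronprop}
\cG(sB[[s]])\,=\,G(sB'[[s]])^\Gamma\;.
\end{equation}
Thus our definition is de Shalit's recipe (\cite{CY}, Appendix), and for a torus it gives the conductor of \cite{CK}.

Let $A$ be the twist of an abelian $k$-variety $A_0$ with $\Gamma$-action. Its N\'eron model arises from the flat closure of $A$ in $\mathrm{Res}_{\O_L/\O_K}A_0$ by repeated dilatation of the reduced special fiber (\cite{BLR} 7.1, 7.2). As $k[[s]]$ is reduced, these dilatations do not change the $\O_K[[s]]$-points. Hence $c(A)=c(\hat A_0)$. Every $\Gamma$-group isogenous to $\hat A_0$ is the formal group of a quotient of $A_0$. So $c^{\min}(\hat A_0)$ is the least conductor of an abelian variety which is $K$-isogenous to $A$ and constant over $L$.

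\begin{lem}\label{bclem}
The formation of $\cG$ commutes with Zariski localization, with completion at a closed point and with extension of $\Omega$.
\end{lem}
\begin{proof}
It suffices to treat $\Lie\cG$. The $W_r(B)$-module $M_r=M(G_{B'})/V^r$ is finite, and the traces have finite colength in $M_r^\Gamma$. So the system $(M_r^\Gamma)_r$ is Mittag-Leffler, and $\Lie\cG$ is the image of $M_r^\Gamma\to M_1$ for large $r$. Each of the three extensions $B\to\tilde B$ is relatively perfect and induces a flat map on $W_r$. It therefore commutes with $M_r$, as one sees on the graded pieces, and with invariants and images.
\end{proof}

Let $c_j$ and $\Ar_j$ be the conductor and the Artin character of the $j$-th member of $\cR$. From now on, we write
\[
c(G)=\sum_jc_j(G)\in\tfrac1{|\Gamma|}\Z_{\geq0}\;,\qquad\Ar_\cR=\sum_j\Ind_{\Gamma_j}^\Gamma\Ar_j\;,
\]
and $c^{\min}(G)$ is the minimum of this sum on the isogeny class of $G$ over $k$.

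\subsection{The formal group $\Phi_Y(G)$}
A \emph{cover} is a smooth projective curve $Y$ over some $\Omega$, possibly disconnected, with a generically free action of $\Gamma$ such that $\pi:Y\to C=Y/\Gamma$ has type $n\cR$ for some $n\geq1$. By Lemma \ref{bclem}, a $\Gamma$-group $G$ has a N\'eron model $\cG$ over $C$, and $\deg\Lie\cG=-n\,c(G)$.

Choose a finite set $o\subset C$ of unbranched points which meets each component. For a nilpotent $\Omega$-algebra $\n$, put
\[
\Phi_Y(G)(\n)\,:=\,H^1\big(C,\cG(\n\otimes\O_C(-o))\big)\;.
\]
The bundle $\Lie\cG(-o)$ is contained in $\Lie G\otimes\pi_*\O_Y(-\pi^{-1}o)$, so it has cohomology only in degree one. By d\'evissage, $\Phi_Y(G)$ is an exact functor. Hence it is a formal group with Lie algebra $H^1(C,\Lie\cG(-o))$. The same argument applies to flat families of nodal curves with this vanishing on the fibers, and the result commutes with base change.

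Let $Z\supseteq o$ be a finite set of unbranched points, and let $K_x$ be the local field at $x$. D\'evissage to the case $\n^2=0$ gives an exact sequence
\begin{equation}\label{cech}
0\to\cG(\n\otimes\O(C-Z))\to\bigoplus_{x\in Z}\frac{\cG(\n\otimes K_x)}{\cG(\n\otimes\hat\O_x(-o))}\xrightarrow{\ \sum\partial_x\ }\Phi_Y(G)(\n)\to0\;.
\end{equation}
It also shows that the maps $\partial_x$, for one arbitrary unbranched point $x$ on each component, are already jointly surjective.

\begin{defi}
A cover $Y$ is \emph{good} for an isogeny $f$ of $\Gamma$-groups if $\Phi_Y(f)$ has finite kernel.
\end{defi}

Adding a point to $o$ replaces $\Phi_Y(G)$ by an extension of it by $G$. So goodness does not depend on $o$.

\subsection{A lower bound for the base change conductor}
Let $Y$ be connected of type $n\cR$, with $C$ of genus $g$. We define class functions $a_Y^\lambda$ and an isogeny invariant $\sigma_Y$ by
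\[
h_Y^\lambda=n\,a_Y^\lambda+\varepsilon_\lambda\big((g-1)\mathbf r_\Gamma+\mathbf 1_\Gamma\big)\;,\qquad
\sigma_Y(G)=\sum_{\lambda,\mu}(\mu-\lambda)_+(a_Y^\lambda|\chi_{G,\mu})\;.
\]
The Lefschetz formula (cf.\ \cite{Se} VI \S4) and Poincar\'e duality give
\begin{equation}\label{weil}
\sum_\lambda a_Y^\lambda=\Ar_\cR\;,\qquad a_Y^{1-\lambda}=\overline{a_Y^\lambda}\;.
\end{equation}

\begin{prop}\label{ineqprop}
We have $c(G)\geq\sigma_Y(G)$, with equality if and only if $Y$ is good for $p:G\to G$.
\end{prop}
\begin{proof}
Put $D=M(G_\Omega)_\Q$, and let $\cM$ be the sheaf $U\mapsto M(G_U)$ on $Y$. It is a $W\O_Y$-module which is acyclic on affine open sets. The projection from crystalline cohomology to $H^1(Y,W\O)$, followed by multiplication, gives a map
\[
H^1_{\rm cris}(Y)\otimes D\to H^1(Y,\cM)_\Q
\]
which is functorial in $Y$ and $G$ and commutes with $F$. We claim that it identifies the target with the quotient of the source on which $F$ has slopes $<1$.

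The claim does not involve $\Gamma$. Up to isogeny, $G$ is a direct factor of the formal Picard group of an abelian variety $X$ (cf.\ \cite{Ta}), so we may assume that $G$ is this group. Then $\cM(U)=H^1(U\times X,W\O)$ for affine $U$, as in \cite{AM}. Cover $Y$ by two affine sets $U_i$. By Mayer--Vietoris, $H^1(Y,\cM)$ is the group of classes in $H^2(Y\times X,W\O)$ which vanish on both $U_i\times X$. By the theorem of Bloch and Illusie (\cite{Il} II.3), $H^2(Y\times X,W\O)_\Q$ is the slope $<1$ quotient of $H^2_{\rm cris}(Y\times X)_\Q$, compatibly with cup products. Multiplication by $2$ on $X$ acts as $2$ on $H^1(Y,\cM)_\Q$, so this subspace lies in the image of the K\"unneth component $H^1(Y)\otimes H^1(X)$. It contains that image, because $H^1(U_i,W\O)=0$. The claim follows.

Let $o$ be one point. The Cartier module of $\Phi_Y(G)$ is $H^1$ of the kernel of evaluation at $o$ on $(\pi_*\cM)^\Gamma$. We get an exact sequence
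\[
0\to D^\Gamma\to D\to M(\Phi_Y(G))_\Q\to H^1(Y,\cM)_\Q^\Gamma\to0\;.
\]
On the product of the slope $\lambda$ part of $H^1_{\rm cris}(Y)$ with the part of $D$ of $V$-slope $\mu$, the operator $F$ has slope $\lambda+1-\mu$, so $V=pF^{-1}$ has slope $\mu-\lambda$. The slopes of $V$ on $M(\Phi_Y(G))_\Q$ therefore add up to
\[
\sum_\mu\mu\,(\mathbf r_\Gamma-\mathbf 1_\Gamma|\chi_{G,\mu})+\sum_{\lambda,\mu}(\mu-\lambda)_+(h_Y^\lambda|\chi_{G,\mu})\,=\,n\,\sigma_Y(G)+g\dim G\;.
\]
On the other hand, Riemann--Roch gives
\begin{equation}\label{rr}
\dim\Phi_Y(G)\,=\,n\,c(G)+g\dim G\;.
\end{equation}
We conclude by \eqref{dimineq}.
\end{proof}

\section{The kernel and the cokernel of an isogeny}\label{kersec}

In this section, $f:G\to G'=G/N$ is an isogeny of $\Gamma$-groups with $pN=0$, and $Y$ is a cover over $\Omega$. We attach local data to the kernel and to the cokernel of $\Phi_Y(f)$. Sewing will pair them with each other.

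Let $Y^\circ$ be the complement of $\pi^{-1}o$ and of the ramification points. A \emph{disc} is a point of $Y^\circ$ together with a formal parameter. Let $\bC_G$ be the affine group scheme $A\mapsto G(wA[[w]])$. We choose coordinates on $G$ and give the coefficients of $w^i$ the weight $i$. The group law and the map $f:\bC_G\to\bC_{G'}$ are then homogeneous. For any $k$-algebra $A$, the map $\beta\mapsto f^{-1}(\beta)$ gives an isomorphism
\begin{equation}\label{kummer}
\bC_{G'}(A)/f\bC_G(A)\,\cong\,\ker\big(H^1_{\rm fl}(A[[w]],N)\to H^1_{\rm fl}(A,N)\big)\;.
\end{equation}
Indeed, by smoothness, a trivialization of the induced $G$-torsor over $A$ lifts successively to all $A[w]/w^r$.

\subsection{The kernel}
Let $\xi\in\ker\Phi_Y(f)(\n)$. We use \eqref{cech} with $Z=o$ and represent $\xi$ by polar parts $a$ at $o$. Then $f(a)$ is the polar part of a unique $b\in\cG'(\n\otimes\O(C-o))$. Another choice of $a$ changes $b$ by an element of $f\cG(\n\otimes\O(C-o))$. For a disc $Q$ with parameter $w$, we expand $b$ at $Q$ and put
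\[
\beta_Q(\xi)\,:=\,b(w)-b(0)\,\in\,G'(w\n[[w]])/fG(w\n[[w]])\;.
\]
This is additive in $\xi$.

The torsor $f^{-1}(b)$ away from $\pi^{-1}o$ and the torsor $f^{-1}(b-f(a))$ near $\pi^{-1}o$ are glued by translation by $a$. We obtain a $\Gamma$-equivariant $N$-torsor $T_\xi$ on $Y\otimes(\Omega\oplus\n)$ which is trivial along $\pi^{-1}o$. For $\xi$ with values in $\Omega[[s]]$, Grothendieck's existence theorem gives a torsor $T_\xi$ on $Y_{\Omega[[s]]}$.

For the rest of this subsection, let $Y$ be connected. Modulo torsors from the base, $N$-torsors on $Y$ are classified by the separated scheme $\underline{\Hom}(N^\vee,\Pic_Y)$, where $N^\vee$ is the Cartier dual. Over an algebraically closed field, they come from extensions of the Jacobian by $N$; see \cite{Mi} III \S4. Let $t_\xi:N^\vee\to\Pic_Y$ be the class of $T_\xi$. For a subgroup $N'\subseteq N$, we say that $\xi$ \emph{comes from} $N'$ if $t_\xi$ vanishes on $(N/N')^\vee$.

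\begin{lem}\label{torsorlem}
Let $N'\subseteq N$ be $\Gamma$-stable. An $\Omega[[s]]$-point $\xi$ of $\ker\Phi_Y(f)$ comes from $N'$ if and only if it maps to zero in $\Phi_Y(G/N')$.
\end{lem}
\begin{proof}
The torsor attached to the image of $\xi$ is $T_\xi/N'$, so we may assume $N'=0$. Suppose that $t_\xi=0$. Since $T_\xi$ is trivial along $\pi^{-1}o$, it has a section. Thus $b=f(b')$ with $b'\in G(s\O(Y-\pi^{-1}o)[[s]])$, where $b'-a$ is regular along $\pi^{-1}o$. The infinitesimal group $N$ has no nonzero points in reduced rings. Hence $b'-a$ vanishes along $\pi^{-1}o$, and $b'$ is unique and therefore $\Gamma$-invariant. By \eqref{neronprop}, $b'$ is a section of $\cG$, so $\xi=0$. The converse is clear.
\end{proof}

\begin{lem}\label{genlem}
Let $\ell:\bC_{G'}\to\G_a$ be a nonzero homomorphism over $\Omega$ with $\ell\circ f=0$. There is a proper $\Gamma$-stable subgroup $N_\ell\subset N_\Omega$, independent of $Y$, with the following property. If an $\Omega[[s]]$-point $\xi$ of $\ker\Phi_Y(f)$ satisfies $\ell(\beta_Q(\xi))=0$ for all discs $Q$, then $\xi$ comes from $N_\ell$.
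\end{lem}
\begin{proof}
Let $E$ be an algebraic closure of $\Omega((s))$, and put $H(\cdot)=H^1_{\rm fl}(E[[w]],\cdot)$. This functor is right exact on finite commutative $E$-groups, since these have two-term resolutions by smooth groups and $E[[w]]$ is strictly henselian. By \eqref{kummer}, $\ell$ is a nonzero additive function on $H(N)$. Let $N_1$ be the sum of all subgroups $N'\subseteq N_E$ such that $\ell$ kills the image of $H(N')$. By right exactness, $N_1$ has the same property, so $N_1\neq N_E$. It is stable under $\mathrm{Aut}(E/\Omega)$, hence defined over $\Omega$. We put $N_\ell=\bigcap_{\gamma\in\Gamma}\gamma N_1$.

Let $T$ be the base change of $T_\xi$ to $Y_E$. Consider the function $Q\mapsto\ell(Q^*T)$ on $Y^\circ(E[[w]])$. It is a regular function on the arc scheme of $Y_E^\circ$: apply \eqref{kummer} to $Q^*T-Q(0)^*T$ for the universal arc $Q$. Its value on a disc defined over $\Omega$ is $\ell(\beta_Q(\xi))=0$. These discs are Zariski dense, so the function vanishes.

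Let $J$ be the Jacobian of $Y_E$, and let $\tilde J$ be an extension of $J$ by $N_E$ which induces $T$. Then $\tilde J_{\rm red}\to J$ is an isogeny of abelian varieties. Let $N'\subseteq N_E$ be its kernel, so that $T/N'$ is trivial. As $\tilde J_{\rm red}$ is smooth, the boundary map $J(E[[w]])\to H(N')$ is onto. Moreover, the image of $Y^\circ(E[[w]])$ generates $J(E[[w]])$. Indeed, the sum map $(Y^\circ)^{\dim J}\to J$ is generically \'etale, so all arcs in a dense open subset of $J$ lift, and every arc in $J$ is a sum of two such arcs. Hence $\ell$ kills the image of $H(N')$, and $N'\subseteq N_1$.

So $t_\xi$ vanishes on $(N/N_1)^\vee$ over $E$, and hence over $\Omega[[s]]$. By equivariance, it vanishes on all $(N/\gamma N_1)^\vee$. The sum of these groups is $(N/N_\ell)^\vee$.
\end{proof}

\subsection{The cokernel}
Here $Y$ may be disconnected. The cokernel of $\Phi_Y(f)$ is killed by $p$, so it is isomorphic to $\hat\G_a^h$ for some $h$. Let $\Psi$ be the group of homomorphisms $\psi:\Phi_Y(G')\to\hat\G_a$ with $\psi\circ\Phi_Y(f)=0$. It is free of rank $h$ over the ring of additive power series.

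Let $P$ be a disc with parameter $z$. It identifies $\cG'$ with $G'$ near $\pi(P)$, and we write $\partial_P$ for the resulting map in \eqref{cech}. For $\psi\in\Psi$ and $\beta\in G'(w\n[w])$, the element $\psi\partial_P(\beta(1/z))$ is given by a power series in the coefficients of $\beta$. We decompose this series by weight:
\[
\psi\partial_P(\beta(1/z))\,=\,\sum_{\nu\geq1}\psi_\nu(P,\beta)\;.
\]
Each $\psi_\nu(P,\cdot)$ is a polynomial. By homogeneity, it is a homomorphism $\bC_{G'}\to\G_a$ which kills $f\bC_G$. Only poles of bounded order enter in a given weight, so $\psi_\nu$ depends on a finite jet of $P$ only. Its coefficients are regular functions of that jet, as one sees by applying the construction to the universal jet. Since the $\partial_P$ are jointly surjective, the $\psi_\nu$ all vanish only if $\psi=0$.

\begin{defi}
The \emph{leading form} of a nonzero $\psi\in\Psi$ is the first $\psi_\nu$ which is nonzero as a function of $(P,\beta)$.
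\end{defi}

\begin{lem}\label{leadlem}
There are leading forms $\ell_1,\dots,\ell_h$ such that the functions $\ell_i^{p^e}$, for $1\leq i\leq h$ and $e\geq0$, are linearly independent over $\Omega$.
\end{lem}
\begin{proof}
The leading forms of weight $\nu$, together with $0$, form a vector space $\Lambda_\nu$. The $p$-th power map $\Lambda_\nu\to\Lambda_{p\nu}$ is semilinear and injective. Put $h'=\sum_{p\nmid\nu}\sup_e\dim\Lambda_{\nu p^e}$. If $h'\geq h$, we choose independent elements in a single $\Lambda_{\nu p^e}$ for each of finitely many $\nu$ prime to $p$, and we are done.

If $h'<h$, then $\bigoplus\Lambda_\nu$ is spanned by the iterated $p$-th powers of the leading forms of $h'$ elements $\psi^{(i)}\in\Psi$. Removing leading forms one at a time, we can write any $\psi\in\Psi$ as a sum of additive power series in the $\psi^{(i)}$. This is impossible, since $\Psi$ has rank $h$.
\end{proof}

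\section{Sewing of covers}\label{sewsec}

\subsection{Behavior of the kernel under sewing}
A \emph{handle} on a cover $Y$ is a pair $(P,Q)$ of discs, with parameters $z$ and $w$. Let $(P_1,Q_1),\dots,(P_r,Q_r)$ be handles whose $2r$ centers lie in distinct orbits. We identify $\gamma P_i$ with $\gamma Q_i$ for all $\gamma$ and $i$, and we smooth the nodes by formal patching (cf.\ \cite{HS}). The result is a flat projective curve over $\Omega[[q]]$ with an action of $\Gamma$. Modulo each power of $q$, it is constant away from the nodes. At a node it is given by $zw=q$, and it is glued to the two punctured discs through $w=q/z$ and $z=q/w$. Its geometric generic fiber $Y^*$ is smooth. The action is constant near the ramification points and free elsewhere, so $Y^*$ is a cover of the same type as $Y$.

\begin{lem}\label{existlem}
Connected covers exist.
\end{lem}
\begin{proof}
By Katz--Gabber \cite{Ka2}, the $j$-th local action occurs at $\infty$ in a $\Gamma_j$-cover of $\P^1$ which is tame at $0$ and \'etale elsewhere. Let $n$ be the prime-to-$p$ part of $|\Gamma|$. Pull back along a Kummer cover of degree $n$ which is branched only at $0$ and $1$. By Abhyankar's lemma, the result is branched only at the $n$ points above $\infty$. Induce to $\Gamma$, take the disjoint union of these curves and of $\Gamma\times\P^1$, and sew along enough handles.
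\end{proof}

\begin{lem}\label{sewlem}
Let $f:G\to G'$ be an isogeny of $\Gamma$-groups.
\begin{enumerate}
\item If $Y$ is good for $f$, then so is $Y^*$.
\item Let $p\ker f=0$ and $Y=Y'\sqcup Y''$, with all $P_i$ on $Y'$ and all $Q_i$ on $Y''$. If $Y^*$ is not good for $f$, then $\ker\Phi_Y(f)$ has a nonzero $\Omega[[s]]$-point $(\xi',\xi'')$ such that
\[
\sum_i\ell'(P_i,\beta_{Q_i}(\xi''))=0\quad\text{and}\quad\sum_i\ell''(Q_i,\beta_{P_i}(\xi'))=0
\]
for all leading forms $\ell'$ on $Y'$ and $\ell''$ on $Y''$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal C$ be the quotient of the sewn curve by $\Gamma$. The points of $o$ give constant sections. Modulo each power of $q$, we glue the constant family $\cG$ away from the nodes with the \'etale descent of $G$ away from the branch points. By Grothendieck's existence theorem, this defines a formal group over $\mathcal C$. By Lemma \ref{bclem}, applied at the branch points, its geometric generic fiber is the N\'eron model for $Y^*$. We obtain a formal group $\Phi(G)$ over $\Omega[[q]]$ with geometric generic fiber $\Phi_{Y^*}(G)$. Its special fiber is an extension of $\Phi_Y(G)$ by $G^r$. So the special fiber of $\ker\Phi(f)$ maps to $\ker\Phi_Y(f)$ with finite kernel, and (i) follows from Lemma \ref{limitlem} (i).

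For (ii), let $R$ be the coordinate ring of $\ker\Phi(f)$ modulo its $q$-power torsion. By Lemma \ref{limitlem} (ii), $R/qR$ has positive dimension. Hence it has an $\Omega[[s]]$-point with nonzero image $(\xi',\xi'')$ in $\ker\Phi_Y(f)$.

Using \eqref{cech} on $\mathcal C$, we represent the universal $R$-point by a pair $(a,b)$ as in Section \ref{kersec}, compatibly over the artinian quotients of $R$. Let $\n$ be the maximal ideal of such a quotient. The algebra $\n[[z,w]]/(zw-q)$ is the direct sum of its subalgebras $\n[[z]]$ and $w\n[[w]]$. By d\'evissage, the expansion of $b$ at the $i$-th node is uniquely a sum
\[
\alpha_i(z)+\beta_i(w)\;,\qquad\alpha_i\in G'(\n[[z]]),\quad\beta_i\in G'(w\n[[w]])\;.
\]
Now restrict $b$ to the complement of $o$ and of the nodes in $Y'/\Gamma$, where the family is constant. This section has polar part $f(a)$ at $o$ and polar part $\beta_i(q/z)$ at $P_i$. By \eqref{cech}, the sum $\sum_i\partial_{P_i}(\beta_i(q/z))$ lies in the image of $\Phi_{Y'}(f)$. For every $\psi$ in the group $\Psi$ of $Y'$, we thus have
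\[
\sum_\nu q^\nu\sum_i\psi_\nu(P_i,\beta_i)\,=\,0\quad\text{in }R\;.
\]
Since $q$ is not a zero divisor, the leading form $\ell'$ of $\psi$ satisfies $\sum_i\ell'(P_i,\beta_i)=0$ in $R/qR$. At our $\Omega[[s]]$-point, $\beta_i$ represents $\beta_{Q_i}(\xi'')$. This proves the first equation, and the second is symmetric to it.
\end{proof}

\subsection{Existence of good covers}
We say that a cover \emph{improves} $Y$ if it is good for every isogeny of $\Gamma$-groups over $k$ for which $Y$ is good. It may be defined over a larger field and have more branch points.

\begin{prop}\label{keyprop}
Let $G$ be a $\Gamma$-group, and let $N\subseteq G[p]$ be a $\Gamma$-stable subgroup. Assume that $c(G/N')\geq c(G)$ for all $\Gamma$-stable subgroups $N'\subseteq N$ over $k$. Then every connected cover $Y$ is improved by a connected cover which is good for $f:G\to G/N$.
\end{prop}
\begin{proof}
We use induction on the order of $N$, the case $N=0$ being trivial.

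\emph{Step 1: removing the proper subgroups.} Let $\cH$ be the projective $k$-scheme of proper $\Gamma$-stable subgroups of $N$. Let $Z_Y\subseteq\cH_\Omega$ be the set of geometric points $N'$ for which the locus of points of $\ker\Phi_Y(f)$ coming from $N'$ has positive dimension. It is closed by Lemma \ref{limitlem} (i). By Lemma \ref{torsorlem}, a $k$-point $N'$ lies in $Z_Y$ exactly when $Y$ is not good for $G\to G/N'$. These points form a closed subset of $\cH(k)$, which can only shrink when $Y$ is improved. By the induction hypothesis, any given point can be removed from it. As $\cH$ is noetherian, we may thus assume that $Z_Y$ has no $k$-point.

Put $m=\dim\cH+1$. Embed $\Omega$ in $2m$ ways into a larger field, with images linearly disjoint over $k$. Let $Y'_1,\dots,Y'_m,Y''_1,\dots,Y''_m$ be the resulting conjugates of $Y$. Then
\begin{equation}\label{empty}
Z_{Y''_1}\cap\dots\cap Z_{Y''_m}=\emptyset\;.
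\end{equation}
To see this, expand homogeneous equations of $Z_Y$ in a $k$-basis of $\Omega$. The coefficients are forms over $k$ without a common zero on $\cH$. Hence $Z_Y$ contains no nonempty subvariety defined over a field linearly disjoint from $\Omega$. So the dimension of the intersection drops with each new term.

\emph{Step 2: choosing the handles.} Put $Y'=\coprod Y'_v$ and $Y''=\coprod Y''_v$. Let $S=S_1\times\dots\times S_m$ be the reduced kernel of $\Phi_{Y''}(f)$, and let $h$ be the dimension of the cokernel of $\Phi_{Y'}(f)$. Since $c(G/N)\geq c(G)$, formula \eqref{rr} shows that $\dim S\leq h$. We choose $\ell_1,\dots,\ell_h$ for $Y'$ as in Lemma \ref{leadlem}, of weights $\nu_1,\dots,\nu_h$. We do so over the algebraic closure $\Omega'$ of the field generated by the first $m$ copies of $\Omega$. A finite family $\tau$ of handles $(P,Q)$, with $P$ on $Y'$ and $Q$ on $Y''$, defines a homomorphism
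\[
A_\tau:S\to\hat\G_a^h\;,\qquad\xi\mapsto\Big(\sum_{(P,Q)\in\tau}\ell_i(P,\beta_Q(\xi))\Big)_{1\leq i\leq h}\;.
\]
Here we allow any extension field, and the centers need not be distinct. Let $\delta$ be the least value of $\dim\ker A_\tau$.

Replacing the arc $Q(w)$ by $Q(\epsilon w)$ multiplies the $i$-th coordinate of the contribution of $(P,Q)$ by $\epsilon^{\nu_i}$. By Lemma \ref{limitlem} (i), adding handles which are rescaled by an indeterminate $\epsilon$ does not increase $\dim\ker A_\tau$. The jets of the families with exactly $r$ handles between each $Y'_u$ and each $Y''_v$ form an irreducible variety. By the same lemma, its generic point attains the minimum $\delta$ for all large $r$. Let $\tau$ be this generic family. We claim that $\delta=0$.

Suppose not, and let $S_0$ be the reduced kernel of $A_\tau$. Every permutation of the $Y''_v$, together with their handles, is induced by a field automorphism over $\Omega'$. Since $S_0\neq0$, the projection of $S_0$ to \emph{every} $S_v$ is therefore nonzero.

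The image of $A_\tau$ has dimension $<h$. So there is a nonzero additive power series $\eta=\sum_{i,e}\eta_{ie}x_i^{p^e}$ with $\eta\circ A_\tau=0$. Let $\nu$ be the least value of $\nu_ip^e$ with $\eta_{ie}\neq0$, and put
\[
\ell\,=\,\sum_{\nu_ip^e=\nu}\eta_{ie}\,\ell_i^{p^e}\;.
\]
By the choice of the $\ell_i$, there is a disc $P$ on $Y'$ with $\ell(P,\cdot)\neq0$. Let $Q$ be any disc on $Y''$, and add to $\tau$ the handle $(P,Q)$, rescaled by $\epsilon$. Let $R$ be the coordinate ring of the kernel of the resulting homomorphism over the power series ring in $\epsilon$, modulo its $\epsilon$-power torsion. The minimality of $\delta$ and Lemma \ref{limitlem} (ii) give $\dim R/\epsilon R\geq\delta$. Now $\Spec R/\epsilon R$ is contained in $\ker A_\tau$, which is irreducible of dimension $\delta$. Hence it contains $S_0$. Applying $\eta$ to the equations of the kernel, we find
\[
\sum_{i,e}\eta_{ie}\,\epsilon^{\nu_ip^e}\ell_i(P,\beta_Q(\xi))^{p^e}\,=\,0\quad\text{in }R\;.
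\]
We divide by $\epsilon^\nu$ and set $\epsilon=0$. It follows that $\ell(P,\beta_Q(\xi))=0$ on $S_0$, for all $Q$.

Let $N'$ be the proper subgroup which Lemma \ref{genlem} attaches to $\ell(P,\cdot)$. For each $v$, the projection of $S_0$ to $S_v$ gives a nonzero power series valued point which comes from $N'$. So $N'$ lies in all $Z_{Y''_v}$. This contradicts \eqref{empty} and proves the claim.

\emph{Step 3: sewing.} The same holds with $Y'$ and $Y''$ interchanged. Take $r\geq1$ large enough for both directions, and sew $Y'\sqcup Y''$ along the generic family $\tau$. The resulting cover is connected, and it improves $Y$ by Lemma \ref{sewlem} (i). By Step 2, the equations in Lemma \ref{sewlem} (ii) force $\xi''=0$ and $\xi'=0$. So the cover is good for $f$.
\end{proof}

\begin{cor}\label{minmaxcor}
We have $c^{\min}(G)=\max_Y\sigma_Y(G)$, where $Y$ ranges over the connected covers. For any finitely many $\Gamma$-groups, the maxima are attained by a common cover.
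\end{cor}
\begin{proof}
We may assume that each given $G$ has minimal conductor in its isogeny class. Then $N=G[p]$ satisfies the hypothesis of Proposition \ref{keyprop}. Starting from Lemma \ref{existlem}, we apply that proposition to the given groups in turn, and we conclude by Proposition \ref{ineqprop}.
\end{proof}

\section{A formula for the minimal base change conductor}\label{formulasec}

We now show that one cover suffices for all $\Gamma$-groups. Our main result is the following.

\begin{thm}\label{mainthm}
There is a unique family of effective class functions $\Ar_\cR^\lambda$, for $\lambda\in\Q\cap[0,1]$, almost all zero and with sum $\Ar_\cR$, such that
\[
c^{\min}(G)\,=\,\sum_{\lambda,\mu}(\mu-\lambda)_+(\Ar_\cR^\lambda|\chi_{G,\mu})
\]
for all $\Gamma$-groups $G$. There is a connected cover $Y$ with $a_Y^\lambda=\Ar^\lambda_\cR$ for all $\lambda$.
\end{thm}
\begin{proof}
Let $\chi$ be the character of a $\Z_p[\Gamma]$-lattice $X$. For $\mu\in\Q\cap[0,1]$, we put
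\[
\sigma_{Y,\chi}(\mu)=\sum_\lambda(\mu-\lambda)_+(a_Y^\lambda|\chi)\;,\qquad\sigma_\chi(\mu)=\sup_Y\sigma_{Y,\chi}(\mu)\;.
\]
These functions vanish at $0$. They are convex, because $a_Y^\lambda$ is effective for $0<\lambda<1$. Let $\mu>0$ have denominator $d$, and let $H_\mu$ be an isoclinic formal group of height $d$ and dimension $d\mu$. Corollary \ref{minmaxcor} gives
\begin{equation}\label{integral}
d\,\sigma_\chi(\mu)\,=\,c^{\min}(H_\mu\otimes_{\Z_p}X^\vee)\,\in\,\tfrac1{|\Gamma|}\Z_{\geq0}\;,
\end{equation}
and it shows that any finitely many of the suprema are attained simultaneously.

Put $\alpha=(\Ar_\cR|\chi)$. By \eqref{weil},
\begin{equation}\label{duality}
\sigma_{Y,\chi}(\mu)\,=\,\sigma_{Y,\overline\chi}(1-\mu)+\alpha\mu-\sigma_{Y,\overline\chi}(1)\;.
\end{equation}
In particular, $\sigma_{Y,\chi}(1)+\sigma_{Y,\overline\chi}(1)=\alpha$. Both summands can be maximized at once, so each is independent of $Y$. Hence \eqref{duality} also holds for the suprema. The convex functions $\sigma_\chi$ and $\sigma_{\overline\chi}$ are nonnegative and vanish at $0$, so they are nondecreasing. It follows that all difference quotients of $\sigma_\chi$ lie in $[0,\alpha]$.

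Fix a positive integer $B\geq|\Gamma|\alpha$. Let $\mu<\mu'$ be neighbors in the Farey sequence of order $B$, with denominators $d$ and $d'$. Their mediant $\mu''$ has denominator $d+d'>B$. Let $s$ and $s'$ be the difference quotients of $\sigma_\chi$ on $[\mu,\mu'']$ and $[\mu'',\mu']$. Then
\[
d\,\sigma_\chi(\mu)+d'\sigma_\chi(\mu')-(d+d')\sigma_\chi(\mu'')\,=\,\frac{s'-s}{d+d'}\,\in\,\Big[0,\frac1{|\Gamma|}\Big)\;.
\]
By \eqref{integral}, this number is zero. So $\sigma_\chi$ is affine on $[\mu,\mu']$. A convex function which agrees with $\sigma_\chi$ at $\mu$, $\mu''$ and $\mu'$ then agrees with it on the whole interval.

Choose $Y$ which attains the suprema at all these Farey fractions and mediants, for all irreducible $\Q_p[\Gamma]$-modules. Then $\sigma_{Y,\chi}=\sigma_\chi$ for each of them. We put $\Ar^\lambda_\cR=a_Y^\lambda$. Since the $\chi_{G,\mu}$ are effective, $Y$ maximizes $\sigma_Y(G)$ for every $G$, and the formula follows from Corollary \ref{minmaxcor}. The initial slope $(\Ar^0_\cR|\chi)$ of $\sigma_\chi$ is nonnegative, so $\Ar^0_\cR$ and its conjugate $\Ar^1_\cR$ are effective as well. Finally, the values of the formula on the groups $H_\mu\otimes X^\vee$ determine $\Ar_\cR^\lambda$ for $\lambda<1$, and the sum determines $\Ar^1_\cR$.
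\end{proof}

\begin{proof}[Proof of Theorem \ref{introthm1}]
Apply Theorem \ref{mainthm} to the single action of $\Gamma$ on $\O_L$. The symmetry is \eqref{weil}. For a formal torus, the conductor is an isogeny invariant given by $(*)$. Comparing the two formulas yields the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introthm2}]
Part (i) is the inequality $\sigma_{Y,\chi}\leq\sigma_\chi$, together with the equality at $\mu=1$ shown above. For (ii), let the cover of Theorem \ref{mainthm} have type $n_0\cR$ and a base of genus $g_0$. By Proposition \ref{ineqprop}, it is good for multiplication by $p$ on every $\Gamma$-group of minimal conductor. Sew $a$ copies of it into a connected cover $Y$, using $a-1+g-ag_0$ handles. By Lemma \ref{sewlem} (i), $Y$ has the same property. Hence $\sigma_Y=c^{\min}$, which gives $h_Y^\lambda=h^\lambda_{n,g}$.

It remains to descend to $k$. We spread out $Y$ over a $k$-variety, together with the identifications of its local actions modulo $u^r$, for large $r$. The Newton polygons of the isotypic parts are constant on a dense open set (\cite{Ka1} 2.3). By Krasner's lemma, an action which agrees with a given faithful action to high order is conjugate to it. So a general closed fiber is the required cover.
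\end{proof}

\section{Application to wild extensions and ordinary curves}\label{applsec}

\subsection{Properties and examples of the slope decomposition}
The conductor of a $\Gamma$-group does not change when $L$ is enlarged. By uniqueness, the $\Ar^\lambda_{L/K}$ are thus compatible with pushforward to quotients, and they define distributions $\Ar_K^\lambda$ on the absolute Galois group. They also satisfy a Hasse--Arf property.

\begin{cor}\label{hacor}
Let $L/K$ be a $p$-extension, and let $\chi$ be the character of a $\Q_p[\Gamma]$-module. Then $(\Ar^\lambda_{L/K}|\chi)$ is an integer divisible by the denominator of $\lambda$.
\end{cor}
\begin{proof}
The Katz--Gabber cover has a single branch point, so $c(G)=-\deg\Lie\cG$ is an integer. By \eqref{integral}, $\sigma_\chi$ has integer coefficients on each Farey interval. At $\lambda\in(0,1)$, the two adjacent affine functions differ by $(\Ar^\lambda_{L/K}|\chi)(\mu-\lambda)$. For $\lambda=0$ and $\lambda=1$, use the initial slope and the total sum.
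\end{proof}

\begin{cor}
Let $p$ be odd, and let $L/K$ have degree $p$ and a ramification break $d$ which divides $p-1$. Then $\Ar_{L/K}^{i/d}=\mathbf r_\Gamma-\mathbf 1_\Gamma$ for $0\leq i\leq d$, and the other terms vanish.
\end{cor}
\begin{proof}
The curve $y^p-y=x^d$ realizes $L/K$ at its only branch point. By Stickelberger's theorem, each nontrivial character has the slopes $1/d,\dots,(d-1)/d$ on it. This bounds $\sigma_\chi$ from below by the asserted function. Conversely, consider a cover over a finite field with $n$ branch points of break $d$ and a base of genus $g$. By \cite{KM1} Thm.\ 1.1, the Newton polygon of each nontrivial character lies on or above the polygon with $g+n-1$ slopes $0$, as many slopes $1$, and $n$ slopes $i/d$ for each $0<i<d$. Applied to a general specialization of the cover of Theorem \ref{mainthm}, this gives the opposite bound.
\end{proof}

For example, let $d$ be even, and let $E$ be a supersingular elliptic curve over $k$. The Weil restriction of $E_L$ has conductor $(p-1)(d+1)/2$. By the corollary, it is isogenous to a potentially constant abelian variety with conductor $(p-1)(d+2)/4$, and this value is optimal.

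For small $p$, the slopes are far from equidistributed. Let $p=2$, and let $L/K$ be quadratic with break $d$ and character $\chi$. All formal groups of dimension one and height two over $k$ are isomorphic. Tate's algorithm shows that the twist $y^2+y=x^3+t^{-d}$ has conductor $c=\lceil d/6\rceil$. Hence
\[
\sum_{\lambda<1/2}(1-2\lambda)(\Ar_{L/K}^\lambda|\chi)\,=\,\lceil d/6\rceil\;,
\]
whereas equidistribution would give about $d/4$.

\begin{remark}\label{nonconstrem}
Potential constancy is needed in Theorem \ref{introthm1}. For $p=3$, the curve $y^2=x^3+t^2x^2+t^2$ acquires good supersingular reduction over a cyclic cubic extension, and it has $c=2/3$. The corresponding twist of its special fiber, and every potentially constant curve isogenous to that twist, has a positive integer as its conductor, by the proof of Corollary \ref{hacor}.
\end{remark}

\subsection{Ordinary covers with prescribed ramification}
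Nakajima proved that a finite group acts on an ordinary curve with trivial second ramification groups (\cite{Na} Thm.\ 2). We obtain a converse. Let $\theta_j$ be the Teichm\"uller lift of the character of $\Gamma_j$ on $(u)/(u^2)$. On the nontrivial elements of $\Gamma$ of order prime to $p$, we define
\[
\Theta_\cR\,=\,\sum_j\Ind_{\Gamma_j}^\Gamma\frac1{1-\theta_j}\;.
\]

\begin{cor}\label{ordcor}
A connected ordinary cover of type $n\cR$ exists for some $n\geq1$ if and only if all $\Gamma_j$ have trivial second ramification group and $\Theta_\cR$ takes its values in $\Q_p$.
\end{cor}
\begin{proof}
By Nakajima's theorem, we may assume that the second ramification groups are trivial. Then $uk[[u]]$ is a projective $k[\Gamma_j]$-module (\cite{Ko} Thm.\ 1.1). Let $Y$ be a connected cover over $k$, and let $o$ be one point. Let $\mathcal I$ be the ideal of the reduced divisor $Y-Y^\circ$, and put $\Pi=H^1(Y,\mathcal I)$. An invariant \v Cech complex for $\mathcal I$ consists of projective $k[\Gamma]$-modules, and $H^0(Y,\mathcal I)=0$. So $\Pi$ is projective. By the Chevalley--Weil formula for the cyclic subgroups of order prime to $p$, its Brauer character differs from $-n\Theta_\cR$ by an integer valued function. Thus $\Theta_\cR$ is $\Q_p$-valued exactly when $\Pi$ is isomorphic to its Frobenius twist. If $Y$ is ordinary, Frobenius provides such an isomorphism.

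Conversely, assume that $\Pi$ is isomorphic to its twist. The module $M(G_{k[[u]]})$ is the equivariant direct sum of $M(G)$ and of a $V$-stable part whose $V$-adic graded pieces $\Lie G\otimes uk[[u]]$ are cohomologically trivial. So $(\Lie G\otimes\pi_*\mathcal I)^\Gamma$ is a subsheaf of $\Lie\cG(-o)$ of colength $n\sum_j\dim_k(M(G)^{\Gamma_j}/V)$. By \eqref{rr},
\[
n\,c(G)+g\dim G\,=\,\dim(\Lie G\otimes\Pi)^\Gamma-n\sum_j\dim_k(M(G)^{\Gamma_j}/V)\;.
\]
The last sum is an isogeny invariant. Under an isogeny $M\subseteq M'$, the class of the Lie algebra in the Grothendieck group of $k[\Gamma]$ changes by $[M'/M]-[VM'/VM]$. These two classes are Frobenius twists of each other, so the additive function $\dim(\cdot\otimes\Pi)^\Gamma$ takes the same value on both. Hence $c$ is an isogeny invariant. The formula also shows that $c(H_\mu\otimes X^\vee)$ is proportional to $\dim H_\mu$. So every $\sigma_\chi$ is linear, and $\Ar^\lambda_\cR=0$ for $0<\lambda<1$. The covers of Theorem \ref{introthm2} (ii) are then ordinary.
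\end{proof}

\end{document}
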